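\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Spectral and Nuclear Norms of Kronecker Powers: Dimension-Free Parallel Repetition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral and nuclear norms of higher-order tensors are not multiplicative under Kronecker products. We show that a gap between a tensor norm and the corresponding matrix norm is nevertheless amplified by Kronecker powers, at a rate independent of the dimensions. If the spectral norm of a complex $d$-tensor is at most $1-\eps$ times that of a flattening, then for the $j$th power the ratio is at most $C\exp(-c\eps^{7/2}\sqrt{j}/d)$, with $c$ and $C$ absolute constants. This is a stretched-exponential form of the weak multiplicativity conjecture for separable states. The conjectured exponent is linear in $j$ and remains open. We obtain the bound from a dimension-free concentration inequality. That inequality also shows that the nuclear norm of the powers of a state far from separable grows like $\exp(\Omega(\sqrt{j}))$, and that polynomially many plain parallel repetitions make the error of any $\mathsf{QMA}(2)$ verifier exponentially small. Over $\R$, the amplification fails for a $2\times2\times2$ tensor.
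\end{abstract}
\maketitle

\section{Introduction}

The spectral norm of a $d$-tensor $A\in\C^{n_1\times\dots\times n_d}$ is
\[
\|A\|_\sigma=\max\bigl\{|\langle A,x_1\otimes\dots\otimes x_d\rangle| : \|x_1\|=\dots=\|x_d\|=1\bigr\},
\]
and the nuclear norm $\|A\|_*$ is its dual. Friedland and Lim \cite{FL} developed the basic theory of these norms, compared them with the matrix norms of flattenings, and related them to quantum separability. Here we study their behavior under the Kronecker product. For $B\in\C^{m_1\times\dots\times m_d}$, this is the $d$-tensor $A\boxtimes B\in\C^{n_1m_1\times\dots\times n_dm_d}$ obtained from $A\otimes B$ by merging corresponding indices (see, e.g., \cite{Der}).

Both norms are multiplicative when $d=2$. When $d\ge3$, let $\flat(A)$ be the $n_d\times n_1\cdots n_{d-1}$ flattening of $A$. We then have the elementary bounds
\begin{equation}\label{eq:sandwich}
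\|A\|_\sigma^j\le\|A^{\boxtimes j}\|_\sigma\le\|\flat(A)\|_\sigma^j,
\qquad
\|\flat(A)\|_*^j\le\|A^{\boxtimes j}\|_*\le\|A\|_*^j .
\end{equation}
Suppose that $\|A\|_\sigma\le(1-\eps)\|\flat(A)\|_\sigma$. Must $\|A^{\boxtimes j}\|_\sigma/\|\flat(A)\|_\sigma^j$ be small once $j$ is large in terms of $\eps$ and $d$, however large the dimensions are?

The question is usually posed for operators. Call an operator $M$ on $\C^{n_1}\otimes\dots\otimes\C^{n_d}$ a \emph{test} if $0\preceq M\preceq I$. Its spectral norm as a $2d$-tensor is the largest probability with which it accepts a separable state, often written $h_{\mathrm{Sep}}(M)$. Multiplicativity fails for tests \cite{WH,HW}, as does additivity of the related minimum output entropy \cite{Has}. In fact a second copy may gain almost nothing: the projector $M$ onto the skew-symmetric part of $\C^n\otimes\C^n$ has \cite{GHP}
\[
\|M\|_\sigma=\frac12,\qquad \|M\boxtimes M\|_\sigma\ge\frac12\Bigl(1-\frac1n\Bigr).
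\]
Weak multiplicativity, in the form considered by Lancien and Winter \cite{LW} after \cite{HM,Mon}, is the conjecture that for $d=2$ and some positive function $f$,
\begin{equation}\label{eq:conj}
\|M\|_\sigma\le1-\eps\quad\overset{?}{\Longrightarrow}\quad\|M^{\boxtimes j}\|_\sigma\le e^{-f(\eps)j}\quad\text{in all dimensions.}
\end{equation}
Exponential decay is known for separable tests \cite{HM}, for the skew-symmetric projector \cite{CSW}, and for random projectors of suitable rank \cite{Mon}. For general tests, \cite{LW} gives a rate of order $\eps^2/(n_1n_2)$, which guarantees no substantial decay until $j$ is of order $n_1n_2$. To our knowledge, no dimension-free bound tending to zero with $j$ was known.

\subsection{Mathematical properties of Kronecker powers}

Throughout, we write
\begin{equation}\label{eq:Delta}
\Delta=\Delta(j,\eps,d)\coloneqq\exp\bigl(-10^{-7}\eps^{7/2}\sqrt{j}/d\bigr),\qquad 0<\eps\le1.
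\end{equation}
The constants are not optimized. Our main result, in Section~\ref{sec:spectral}, is that for every test in every dimension,
\begin{equation}\label{eq:main}
\|M\|_\sigma\le1-\eps\quad\Longrightarrow\quad\|M^{\boxtimes j}\|_\sigma\le5\Delta .
\end{equation}
The factors need not be equal. For tensors, \eqref{eq:main} gives $\|A^{\boxtimes j}\|_\sigma\le\sqrt{5\Delta}\,\|\flat(A)\|_\sigma^j$, which answers the question above. We fall short of \eqref{eq:conj}, since our exponent is $\sqrt j$ and not $j$. In particular we get no dimension-free bound on $\lim_j\|M^{\boxtimes j}\|_\sigma^{1/j}$.

We deduce \eqref{eq:main} from a concentration inequality (Theorem~\ref{thm:conc}). Measure $j$ tests on a vector that is a product across the $d$ parties but is arbitrarily entangled across the $j$ copies. Then the average outcome is very unlikely to exceed the best single-copy value by $\eps$.

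Section~\ref{sec:nuclear} gives the dual statements. A separable state has nuclear norm $1$, as do all its powers. A state $\rho$ at trace distance $\eps$ from the separable states satisfies
\[
\|\rho^{\boxtimes j}\|_*\ge\frac1{8\Delta},
\]
and $\rho^{\boxtimes j}$ is at trace distance at least $1-5\Delta$ from the separable states. In Section~\ref{sec:base} we show that the complex field is essential. The $2\times2\times2$ tensor used in \cite{FL} to separate real from complex norms has a gap over $\R$ that no Kronecker power amplifies.

The core of the proof is a second moment bound (Theorem~\ref{thm:second}). It makes the vector of one party a product across the copies, at a cost independent of the dimensions, and then moves on to the next party. There are two ingredients. In Section~\ref{sec:hessian} we evaluate an eigenvector equation at a best rank-one approximation of the eigenvector and use the optimality conditions there. The idea of rounding at such a maximizer is the argmax method of Jeronimo, Wu, and Xu \cite{JWX1,JWX2}. This step needs a bound on a certain row norm, which can grow with the dimension. In Section~\ref{sec:second} we show that the terms responsible are almost orthogonal across the copies and may be discarded. The passage from second moments to tails is in the spirit of Gromov and Milman \cite{GM}, and is where the square root arises.

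\subsection{Computational consequences}

In the class $\mathsf{QMA}(2)$, a quantum verifier receives two unentangled proofs. Its soundness error is $\|M\|_\sigma$ for a test $M$ of exponentially large dimension, so the dimension-dependent bounds say nothing about polynomially many repetitions. Aaronson, Beigi, Drucker, Fefferman, and Shor \cite{ABDFS} obtained error reduction under an additivity conjecture. Harrow and Montanaro \cite{HM} obtained it unconditionally, by first replacing the verifier with one whose test is separable. In Section~\ref{sec:qma} we show that no replacement is needed. For any verifier with $d$ unentangled proofs and gap $\eps$, taking $O(d^2m^2/\eps^7)$ parallel repetitions reduces the error to $2^{-m}$.

\section{Tests, product vectors, and Kronecker products}\label{sec:norms}

All spaces are finite-dimensional inner product spaces, over $\C$ except in Section~\ref{sec:base}. We write $x^*y$ for the inner product and $\|x\|$ for the Euclidean norm. We will use the duality $|\langle A,B\rangle|\le\|A\|_*\|B\|_\sigma$ from \cite{FL}.

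A \emph{product vector} in $V_1\otimes\dots\otimes V_d$ is a vector $x_1\otimes\dots\otimes x_d$ with $\|x_k\|=1$ for all $k$. A \emph{state} is a positive semidefinite operator of trace one. It is \emph{separable} if it is a convex combination of operators $xx^*$ with $x$ a product vector. An operator $M$ on $V_1\otimes\dots\otimes V_d$ is regarded as a $2d$-tensor, so $\|M\|_\sigma$ is the maximum of $|y^*Mx|$ over product vectors $x,y$. The first equality below appears for $d=2$ in \cite[Section~8]{FL}.

\begin{lemma}\label{lem:basic}
Let $M\succeq0$. Then $\|M\|_\sigma=\max_x x^*Mx=\max_\omega\tr(M\omega)$, where $x$ ranges over product vectors and $\omega$ over separable states. Furthermore, $\|M\boxtimes I\|_\sigma=\|M\|_\sigma$.
\end{lemma}
\begin{proof}
The first equality follows from $|y^*Mx|^2\le(x^*Mx)(y^*My)$, and the second from linearity. If $x=x_1\otimes\dots\otimes x_d$ with $x_k\in V_k\otimes V_k'$, then $x^*(M\boxtimes I)x=\tr\bigl(M(\omega_1\otimes\dots\otimes\omega_d)\bigr)$, where $\omega_k$ is the reduced state of $x_k$ on $V_k$. The state $\omega_1\otimes\dots\otimes\omega_d$ is separable. This gives $\|M\boxtimes I\|_\sigma\le\|M\|_\sigma$, and the reverse inequality is clear.
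\end{proof}

We will work with an array of spaces $V_{k,i}$, where $k=1,\dots,d$ labels the \emph{party} and $i=1,\dots,j$ labels the \emph{copy}. A product vector is then $x_1\otimes\dots\otimes x_d$, where $x_k$ is any unit vector in $V_{k,1}\otimes\dots\otimes V_{k,j}$. Operators on some of the factors are extended by the identity on the others.

Let $M_i$ be a test on $V_{1,i}\otimes\dots\otimes V_{d,i}$ for each $i$. These tests commute, and their product is $M_1\boxtimes\dots\boxtimes M_j$. Their joint spectral measure in a unit vector $x$ is the law of a random vector $t=(t_1,\dots,t_j)\in[0,1]^j$ satisfying
\begin{equation}\label{eq:outcomes}
\E_x\,\varphi(t_1,\dots,t_j)=x^*\varphi(M_1,\dots,M_j)\,x
\end{equation}
for every function $\varphi$. We call the $t_i$ the \emph{outcomes}. We write $\bar t$ for their average and $\bar t_S$ for their average over $i\in S$.

For a $d$-tensor $A$, we view $\flat(A)$ as a linear map $\C^{n_1}\otimes\dots\otimes\C^{n_{d-1}}\to\C^{n_d}$, and its norms are the usual matrix norms. Then $\|A\|_\sigma$ is the maximum of $\|\flat(A)x\|$ over product vectors $x$. After reordering indices, $\flat(A\boxtimes B)=\flat(A)\otimes\flat(B)$.

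\section{Second derivatives at a best rank-one approximation}\label{sec:hessian}

In this section $U=U_1\otimes\dots\otimes U_q$. For $v=v_1\otimes\dots\otimes v_q$, let $v[i{:}a]$ be the result of replacing $v_i$ by $a$. For $i\ne l$, define $v[i{:}a,\,l{:}b]$ similarly.

\begin{lemma}\label{lem:hessian}
Let $0\ne\psi\in U$ and let $v_1,\dots,v_q$ be unit vectors with $\psi^*v=\|\psi\|_\sigma$. If $a_i,b_i\in U_i$ are orthogonal to $v_i$ for each $i$, then $\psi^*v[i{:}a_i]=0$ for each $i$, and
\[
\Bigl|\sum_{i\ne l}\psi^*v[i{:}a_i,\,l{:}b_l]\Bigr|\le\|\psi\|_\sigma\Bigl(\sum_i\|a_i\|^2\Bigr)^{1/2}\Bigl(\sum_i\|b_i\|^2\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Normalize $\|\psi\|_\sigma=1$ and write $\|a\|^2=\sum_i\|a_i\|^2$. For $z\in\C$, let
\[
f(z)=\psi^*\bigl((v_1+za_1)\otimes\dots\otimes(v_q+za_q)\bigr)=1+c_1z+c_2z^2+\cdots.
\]
Then
\[
|f(z)|\le\prod_i\bigl(1+|z|^2\|a_i\|^2\bigr)^{1/2}=1+\tfrac12|z|^2\|a\|^2+O(|z|^4).
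\]
Letting $z\to0$ with $c_1z\ge0$ gives $c_1=0$. Letting $z\to0$ with $c_2z^2\ge0$ then gives $|c_2|\le\|a\|^2/2$. The first claim is the equation $c_1=0$ when only one $a_i$ is nonzero.

The sum in the second claim is a symmetric bilinear form $\Gamma(a,b)$, and $|\Gamma(a,a)|=2|c_2|\le\|a\|^2$. Polarization gives $|\Gamma(a,b)|\le(\|a\|^2+\|b\|^2)/2$. Rescaling $a$ and $b$ gives $|\Gamma(a,b)|\le\|a\|\|b\|$.
\end{proof}

The next result promotes an inequality for rank-one vectors to an operator inequality. Let $W$ be another space, with orthonormal basis $(e_\gamma)$. A linear map $X_i:U_i\to U_i\otimes W$ may be written $X_i=\sum_\gamma X_{i\gamma}\otimes e_\gamma$ with operators $X_{i\gamma}$ on $U_i$. For a unit vector $v_i\in U_i$, put
\[
\xi_i(v_i)=\sum_\gamma(v_i^*X_{i\gamma}v_i)\,e_\gamma\in W .
\]

\begin{proposition}\label{prop:meanfield}
Let $X_i:U_i\to U_i\otimes W$ be linear maps and $Z_i\succeq0$ operators on $U_i$. Put $Y=\frac1q\sum_iX_i:U\to U\otimes W$ and $Z=\frac1q\sum_iZ_i$. Suppose that, for some $K,\mu\ge0$,
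\begin{enumerate}[\upshape (i)]
\item $\sum_\gamma X_{i\gamma}^*X_{i\gamma}\preceq Z_i$ for each $i$;
\item $\sum_\gamma X_{i\gamma}X_{i\gamma}^*\preceq KZ_i$ for each $i$;
\item $\bigl\|\frac1q\sum_i\xi_i(v_i)\bigr\|^2\le\mu\,v^*Zv$ for all $v=v_1\otimes\dots\otimes v_q$ with unit factors.
\end{enumerate}
Then
\[
Y^*Y\preceq\Bigl(\mu+\frac{1+\sqrt K}{q}\Bigr)Z .
\]
\end{proposition}
\begin{proof}
Let $G=\sum_{i\ne l}\sum_\gamma X_{i\gamma}^*X_{l\gamma}$, a Hermitian operator on $U$. By (i), $q^2Y^*Y\preceq qZ+G$. So it suffices to show that the largest eigenvalue $\lambda$ of $G-(\mu q^2+q\sqrt K)Z$ is nonpositive.

Let $\psi$ be a corresponding eigenvector with $\|\psi\|_\sigma=1$. Choose $v=v_1\otimes\dots\otimes v_q$ with unit factors and $\psi^*v=1$, and put $z=v^*Zv$. Then
\begin{equation}\label{eq:eigen}
\lambda=\psi^*Gv-(\mu q^2+q\sqrt K)\,\psi^*Zv .
\end{equation}
By the first claim of Lemma~\ref{lem:hessian}, $\psi^*Zv=z$. Write
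\[
X_{i\gamma}^*v_i=\overline{\xi_{i\gamma}}\,v_i+a_{i\gamma},\qquad X_{i\gamma}v_i=\xi_{i\gamma}v_i+b_{i\gamma},\qquad a_{i\gamma},b_{i\gamma}\perp v_i ,
\]
where $\xi_{i\gamma}=v_i^*X_{i\gamma}v_i$. When we expand $\psi^*Gv$, the terms with exactly one replaced factor vanish, again by Lemma~\ref{lem:hessian}. Hence
\[
\psi^*Gv=\sum_{i\ne l}\xi_i(v_i)^*\xi_l(v_l)+\sum_\gamma\sum_{i\ne l}\psi^*v[i{:}a_{i\gamma},\,l{:}b_{l\gamma}].
\]
The first sum is real and at most $\|\sum_i\xi_i(v_i)\|^2\le\mu q^2z$. By Lemma~\ref{lem:hessian}, Cauchy--Schwarz in $\gamma$, and (i) and (ii), the second has absolute value at most
\[
\Bigl(\sum_{i,\gamma}\|a_{i\gamma}\|^2\Bigr)^{1/2}\Bigl(\sum_{i,\gamma}\|b_{i\gamma}\|^2\Bigr)^{1/2}\le(Kqz)^{1/2}(qz)^{1/2}=q\sqrt K\,z .
\]
Substituting in \eqref{eq:eigen} gives $\lambda\le0$.
\end{proof}

\section{A dimension-free second moment bound}\label{sec:second}

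We will apply Proposition~\ref{prop:meanfield} with $U$ the space of the first party and $W$ the space of the others. The natural choice of $X_i$ satisfies (i), but it satisfies (ii) only with a constant $K$ depending on the dimensions. The following lemma isolates the offending part. That part moves weight from large to much smaller eigenvalues of a reduced state.

\begin{lemma}\label{lem:split}
Let $y$ be a unit vector in $W=W_1\otimes\dots\otimes W_q$. There are orthogonal projectors $P_1,\dots,P_q$ on $W$ with the following properties.
\begin{enumerate}[\upshape (i)]
\item For any space $U$ and any $w_1,\dots,w_q\in U\otimes W$, we have $\|\sum_iP_iw_i\|^2\le2\sum_i\|w_i\|^2$.
\item For any operator $A$ on $W_i$, we have $\|(I-P_i)Ay\|^2\le q\|A^*y\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$. Write operators on $W_i$ as matrices in an eigenbasis of the reduced state of $y$ on $W_i$, whose eigenvalues we denote by $\lambda_a\ge0$. For such operators $A$ and $B$,
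\begin{equation}\label{eq:gns}
(Ay)^*(By)=\sum_{a,b}\lambda_b\overline{A_{ab}}B_{ab},\qquad\|A^*y\|^2=\sum_{a,b}\lambda_a|A_{ab}|^2 .
\end{equation}
Let $\mathcal R_i$ be the space of matrices supported on $\{(a,b):q\lambda_a<\lambda_b\}$. Let $P_i$ be the orthogonal projector onto $\{Ay:A\in\mathcal R_i\}$. By \eqref{eq:gns}, for any $A$ we have $P_iAy=A'y$, where $A'$ is the restriction of $A$ to this support. Therefore
\[
\|(I-P_i)Ay\|^2=\sum_{q\lambda_a\ge\lambda_b}\lambda_b|A_{ab}|^2\le q\|A^*y\|^2 ,
\]
which is (ii).

For $A\in\mathcal R_i$, \eqref{eq:gns} gives $\|A^*y\|^2\le\|Ay\|^2/q$. If also $B\in\mathcal R_l$ with $l\ne i$, then $A^*$ and $B$ commute, so
\[
|(Ay)^*(By)|=|(B^*y)^*(A^*y)|\le\|Ay\|\|By\|/q .
\]
Thus any vectors $u_i$ in the ranges of the $P_i$ satisfy
\[
\Bigl\|\sum_iu_i\Bigr\|^2\le\sum_i\|u_i\|^2+\frac1q\Bigl(\sum_i\|u_i\|\Bigr)^2\le2\sum_i\|u_i\|^2 .
\]
This proves (i) for $U=\C$. The general case follows by expanding in an orthonormal basis of $U$.
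\end{proof}

\begin{theorem}[Second moment bound]\label{thm:second}
For $i=1,\dots,q$, let $H_i$ be a test on $V_{1,i}\otimes\dots\otimes V_{d,i}$ with $\|H_i\|_\sigma\le\beta$. Let $\bar H=\frac1q\sum_iH_i$. Then every product vector $x$ satisfies
\begin{equation}\label{eq:second}
\|\bar Hx\|^2\le\Bigl(\beta+\frac{8(d-1)}{\sqrt q}\Bigr)\,x^*\bar Hx .
\end{equation}
\end{theorem}
The error term in \eqref{eq:second} is proportional to $x^*\bar Hx$. This matters later, when $x^*\bar Hx$ is the probability of a very rare event.
\begin{proof}
We use induction on $d$. If $d=1$, then $0\preceq\bar H\preceq\beta I$ and the claim is clear.

Let $d\ge2$. Put $U_i=V_{1,i}$ and $W_i=V_{2,i}\otimes\dots\otimes V_{d,i}$. Write $x=u\otimes y$, where $u=x_1\in U$ and $y=x_2\otimes\dots\otimes x_d\in W$. Take the projectors $P_i$ that Lemma~\ref{lem:split} assigns to $y$. Define $X_i:U_i\to U_i\otimes W$ and $Z_i\succeq0$ by
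\[
X_iv=(I-P_i)H_i(v\otimes y),\qquad v^*Z_iv=(v\otimes y)^*H_i(v\otimes y),\qquad v\in U_i .
\]
We verify the three hypotheses of Proposition~\ref{prop:meanfield}, with $K=q$.

Since $H_i^2\preceq H_i$, we have $\|X_iv\|^2\le\|H_i(v\otimes y)\|^2\le v^*Z_iv$. This is (i).

For (ii), fix $v\in U_i$ and an orthonormal basis $(f_a)$ of $U_i$. Consider the operators $A_a=(v^*\otimes I)H_i(f_a\otimes I)$ on $W_i$. We have $v^*X_{i\gamma}f_a=e_\gamma^*(I-P_i)A_ay$. By Lemma~\ref{lem:split}(ii) and the self-adjointness of $H_i$,
\[
\sum_\gamma\|X_{i\gamma}^*v\|^2=\sum_a\|(I-P_i)A_ay\|^2\le q\sum_a\|A_a^*y\|^2=q\|H_i(v\otimes y)\|^2\le q\,v^*Z_iv .
\]

For (iii), we first record the cost of discarding the ranges of the $P_i$. Let $w_1,\dots,w_q$ be vectors in $W$, or in $U\otimes W$, with $\frac1q\sum_i\|w_i\|^2\le m$. The averages $\frac1q\sum_iw_i$ and $\frac1q\sum_i(I-P_i)w_i$ both have norm at most $\sqrt m$. By Lemma~\ref{lem:split}(i), their difference has norm at most $\sqrt{2m/q}$. Hence
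\begin{equation}\label{eq:discard}
\biggl|\,\Bigl\|\frac1q\sum_iw_i\Bigr\|^2-\Bigl\|\frac1q\sum_i(I-P_i)w_i\Bigr\|^2\biggr|\le\frac{3m}{\sqrt q}.
\end{equation}
Now let $v=v_1\otimes\dots\otimes v_q$ have unit factors. The operator $H_i'=(v_i^*\otimes I)H_i(v_i\otimes I)$ is a test on the remaining $d-1$ parties, and $\|H_i'\|_\sigma\le\beta$. Moreover,
\[
\xi_i(v_i)=(I-P_i)H_i'y,\qquad\frac1q\sum_i\|H_i'y\|^2\le\frac1q\sum_iy^*H_i'y=v^*Zv .
\]
Apply \eqref{eq:discard} with $w_i=H_i'y$, and apply the induction hypothesis to the $H_i'$ and $y$. This gives (iii) with $\mu=\beta+(8(d-2)+3)/\sqrt q$.

Since $(1+\sqrt q)/q\le2/\sqrt q$ and $u^*Zu=x^*\bar Hx$, Proposition~\ref{prop:meanfield} yields
\[
\Bigl\|\frac1q\sum_i(I-P_i)H_ix\Bigr\|^2=\|Yu\|^2\le\Bigl(\beta+\frac{8(d-2)+5}{\sqrt q}\Bigr)x^*\bar Hx .
\]
A second application of \eqref{eq:discard}, with $w_i=H_ix$ and $m=x^*\bar Hx$, gives \eqref{eq:second}.
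\end{proof}

\section{Spectral norm of Kronecker powers}\label{sec:spectral}

In this section $d\ge2$, and $M_1,\dots,M_j$ are tests with outcomes $t_1,\dots,t_j$ as in \eqref{eq:outcomes}. We split the copies into random blocks and apply Theorem~\ref{thm:second} to a smooth threshold function of each block average. Different blocks have nearly the same average, so they tend to cross the threshold together. Theorem~\ref{thm:second} allows this only if the tail of $\bar t$ decays quickly at the threshold.

\begin{lemma}\label{lem:tail}
Let $h\ge0$ and $\eps,\kappa\in(0,1]$. Let $q=\lceil(128(d-1)/\kappa)^2\rceil$, assume that $j\ge q$, and let $r=\lfloor j/q\rfloor$. Suppose that
\[
\Prob_x(\bar t_S\ge h+\eps/2)\le1-\kappa/2
\]
for every product vector $x$ and every set $S$ of $r$ copies. Then every product vector $x$ satisfies
\[
\Prob_x(\bar t\ge h+\eps)\le4\exp\Bigl(-\frac{\kappa^{5/2}\eps\sqrt j}{30000\,d}\Bigr).
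\]
\end{lemma}
\begin{proof}
Put $a=\sqrt\kappa/10$ and $\lambda=a\sqrt r$. For $\theta\in[h+\eps/2,\,h+\eps]$, let
\[
g_\theta(s)=\frac1{1+e^{-\lambda(s-\theta)}},\qquad\text{so that}\qquad\partial_sg_\theta=-\partial_\theta g_\theta=\lambda g_\theta(1-g_\theta).
\]
Let $S$ be a uniformly random set of $r$ copies, independent of $t$. Fix a product vector $x$ and define
\[
\gamma_\theta(t)=\E_S\,g_\theta(\bar t_S),\qquad G(\theta)=\E_x\gamma_\theta(t).
\]

We first bound $\E_x\gamma_\theta^2$. Take disjoint sets $S_1,\dots,S_q$ of size $r$. Regard each as a single copy, attaching any leftover copies to the first. Define the tests
\[
H_i=g_\theta\Bigl(\frac1r\sum_{l\in S_i}M_l\Bigr).
\]
Since $g_\theta\le1/2$ below $h+\eps/2$, the hypothesis and Lemma~\ref{lem:basic} give $\|H_i\|_\sigma\le1-\kappa/4$. Also $8(d-1)/\sqrt q\le\kappa/16$. So Theorem~\ref{thm:second} reads
\[
\E_x\Bigl(\frac1q\sum_ig_\theta(\bar t_{S_i})\Bigr)^2\le\Bigl(1-\frac{3\kappa}{16}\Bigr)\E_x\frac1q\sum_ig_\theta(\bar t_{S_i}).
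\]
Average over uniformly random $S_1,\dots,S_q$, and use Jensen's inequality for each fixed $t$. We get
\begin{equation}\label{eq:gamma2}
\E_x\gamma_\theta^2\le(1-3\kappa/16)\,G(\theta).
\end{equation}

We next bound the variance due to the choice of $S$. Fix $t$ and let $\zeta=\sqrt r(\bar t_S-\bar t)$. Hoeffding's bounds for sampling without replacement \cite{Hoe} give $\E_S\zeta^2\le1/4$ and $\E_Se^{s\zeta}\le e^{s^2/8}$ for all real $s$. As $\log g_\theta$ is $\lambda$-Lipschitz and $a\le1$,
\[
g_\theta(\bar t_S)\ge e^{-|\zeta|}g_\theta(\bar t),\qquad|g_\theta(\bar t_S)-g_\theta(\bar t)|\le a|\zeta|e^{|\zeta|}g_\theta(\bar t).
\]
The first inequality, Jensen's inequality, and $\E_S|\zeta|\le1/2$ give
\begin{equation}\label{eq:gammalow}
\gamma_\theta(t)\ge e^{-1/2}g_\theta(\bar t).
\end{equation}
For the second, note that $\zeta^2\le4e^{-2}e^{|\zeta|}$ and $\E_Se^{3|\zeta|}\le2e^{9/8}$, so $\E_S\zeta^2e^{2|\zeta|}\le3.4$. Together with $g_\theta\le1$ and \eqref{eq:gammalow}, this gives
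\begin{equation}\label{eq:var}
\Var_S\,g_\theta(\bar t_S)\le3.4\,a^2g_\theta(\bar t)^2\le6a^2\gamma_\theta(t)\le\frac\kappa{16}\gamma_\theta(t).
\end{equation}

By \eqref{eq:gamma2} and \eqref{eq:var}, $\E_x\E_S\,g_\theta(\bar t_S)^2\le(1-\kappa/8)G(\theta)$. Hence
\[
G'(\theta)=-\lambda\bigl(G(\theta)-\E_x\E_S\,g_\theta(\bar t_S)^2\bigr)\le-\frac{\lambda\kappa}8G(\theta).
\]
Integrating from $h+\eps/2$ to $h+\eps$, with $G\le1$, we obtain
\[
G(h+\eps)\le e^{-\lambda\kappa\eps/16}=\exp\bigl(-\kappa^{3/2}\eps\sqrt r/160\bigr).
\]
If $\bar t\ge h+\eps$, then $\gamma_{h+\eps}(t)\ge e^{-1/2}/2>1/4$ by \eqref{eq:gammalow}. So the probability in question is at most $4G(h+\eps)$. Finally, $q\le(128d/\kappa)^2$ and $r\ge j/(2q)$, and $160\cdot128\sqrt2<30000$.
\end{proof}

\begin{theorem}[Concentration for product vectors]\label{thm:conc}
Let $M_1,\dots,M_j$ be tests on $d$ parties, of arbitrary dimensions, with $\|M_i\|_\sigma\le h$. Then for every $\eps\in(0,1]$ and every product vector $x$,
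\begin{equation}\label{eq:conc}
\Prob_x(\bar t\ge h+\eps)\le4\exp\Bigl(-\frac{\eps^{7/2}\sqrt j}{30000\,d}\Bigr).
\end{equation}
There is an absolute constant $C_0$ such that $\eps^{7/2}$ may be replaced by $\eps$ when $j\ge C_0d^4\eps^{-7}$. By linearity, the same bounds hold for every separable state.
\end{theorem}
\begin{proof}
We may assume that $h+\eps\le1$. We may also assume that $j\ge(128d/\eps)^2$, since otherwise the right-hand side of \eqref{eq:conc} exceeds $1$. By Lemma~\ref{lem:basic}, $\E_x\bar t_S\le h$ for every $S$ and every product vector $x$. Markov's inequality gives
\[
\Prob_x(\bar t_S\ge h+\eps/2)\le\frac h{h+\eps/2}\le1-\frac\eps2 .
\]
So Lemma~\ref{lem:tail} applies with $\kappa=\eps$ and yields \eqref{eq:conc}.

Now let $j\ge C_0d^4\eps^{-7}$ and $\kappa=1$. Then $r\ge C_0d^2\eps^{-7}/2^{15}$. The reduced state of a product vector on any $r$ copies is separable. If $C_0$ is large enough, \eqref{eq:conc} for these $r$ copies and the deviation $\eps/2$ gives $\Prob_x(\bar t_S\ge h+\eps/2)\le1/2$. So Lemma~\ref{lem:tail} applies with $\kappa=1$.
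\end{proof}

Since $4^{7/2}\cdot30000<10^7$, in the notation \eqref{eq:Delta} we have in particular
\begin{equation}\label{eq:quarter}
\Prob_x(\bar t\ge h+\eps/4)\le4\Delta .
\end{equation}
We will also use the trivial bound $e^{-\eps^2j/8}\le\Delta$.

\begin{theorem}[Dimension-free decay]\label{thm:main}
Let $M_1,\dots,M_j$ be tests on $d$ parties, of arbitrary dimensions, with $\|M_i\|_\sigma\le1-\eps$. Then
\[
\|M_1\boxtimes\dots\boxtimes M_j\|_\sigma\le5\Delta(j,\eps,d).
\]
\end{theorem}
\begin{proof}
Let $x$ be a product vector. By the inequality of arithmetic and geometric means and \eqref{eq:quarter} with $h=1-\eps$,
\[
x^*(M_1\boxtimes\dots\boxtimes M_j)x=\E_x\,t_1\cdots t_j\le\E_x\,\bar t^{\,j}\le4\Delta+(1-3\eps/4)^j\le5\Delta .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:tensor}
Let $d\ge3$ and let $A\in\C^{n_1\times\dots\times n_d}$ satisfy $\|A\|_\sigma\le(1-\eps)\|\flat(A)\|_\sigma$. Then
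\[
\|A^{\boxtimes j}\|_\sigma\le\sqrt{5\Delta(j,\eps,d)}\;\|\flat(A)\|_\sigma^j .
\]
\end{corollary}
\begin{proof}
Normalize $\|\flat(A)\|_\sigma=1$. Then $M=\flat(A)^*\flat(A)$ is a test on $d-1$ parties, and $\|M^{\boxtimes j}\|_\sigma=\|A^{\boxtimes j}\|_\sigma^2$ for all $j$. Apply Theorem~\ref{thm:main}, noting that $\Delta$ increases with $d$.
\end{proof}

The same bound controls the minimum output entropy of tensor powers of a quantum channel.

\begin{corollary}
Let $\Phi$ be a quantum channel all of whose output states have largest eigenvalue at most $1-\eps$. Then every output state of $\Phi^{\otimes j}$ has largest eigenvalue at most $5\Delta(j,\eps,2)$. Its von Neumann entropy is therefore at least $\frac12\cdot10^{-7}\eps^{7/2}\sqrt j-\log5$.
\end{corollary}
\begin{proof}
Write $\Phi(\rho)=\tr_{V_2}(T\rho T^*)$, where $T$ is an isometry into $V_1\otimes V_2$, and let $M=TT^*$. The largest output eigenvalue of $\Phi^{\otimes j}$ is the largest squared overlap of a product vector with a unit vector in the range of $T^{\otimes j}$. This is $\|M^{\boxtimes j}\|_\sigma$.
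\end{proof}

\section{Nuclear norm of Kronecker powers}\label{sec:nuclear}

Say that a state $\rho$ is \emph{$\eps$-far from separable} if $\frac12\tr|\rho-\omega|\ge\eps$ for every separable state $\omega$. The first result shows that such a state can be distinguished from all separable states using a number of copies that does not depend on its dimension.

\begin{theorem}\label{thm:states}
Let $\rho$ be a state on $d\ge2$ parties that is $\eps$-far from separable, and let $\Delta=\Delta(j,\eps,d)$. Then there is an orthogonal projector $Q$ with
\begin{equation}\label{eq:Q}
\tr(Q\rho^{\boxtimes j})\ge1-\Delta,\qquad\|Q\|_\sigma\le4\Delta .
\end{equation}
Consequently $\rho^{\boxtimes j}$ is $(1-5\Delta)$-far from separable, and $\|\rho^{\boxtimes j}\|_*\ge1/(8\Delta)$.
\end{theorem}
\begin{proof}
The quantity $\frac12\tr|\rho-\omega|$ is the maximum of $\tr\bigl(M(\rho-\omega)\bigr)$ over tests $M$. By the minimax theorem and Lemma~\ref{lem:basic}, there is a test $M$ with $\tr(M\rho)\ge h+\eps$, where $h=\|M\|_\sigma$. Let each $M_i$ be a copy of $M$. Let $Q$ be the spectral projector of $\frac1j\sum_iM_i$ for the interval $[h+\eps/2,1]$.

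By \eqref{eq:quarter}, $\|Q\|_\sigma\le4\Delta$. In the state $\rho^{\boxtimes j}$ the outcomes are independent, with mean at least $h+\eps$. Hoeffding's inequality gives $\tr(Q\rho^{\boxtimes j})\ge1-e^{-\eps^2j/2}\ge1-\Delta$. This proves \eqref{eq:Q}, and the distance bound follows at once.

By duality, $\|\rho^{\boxtimes j}\|_*\ge(1-\Delta)/(4\Delta)$, which suffices when $\Delta\le1/2$. Otherwise we use $\|\rho^{\boxtimes j}\|_*\ge\tr\rho^{\boxtimes j}=1$, which holds because $\|I\|_\sigma=1$.
\end{proof}

For a general tensor, the behavior of the nuclear norm in \eqref{eq:sandwich} is governed by a state attached to the flattening.

\begin{corollary}
Let $d\ge3$ and $0\ne A\in\C^{n_1\times\dots\times n_d}$. Let $F=\flat(A)$, and consider the state $\rho=(F^*F)^{1/2}/\|F\|_*$ on $d-1$ parties. If $\rho$ is separable, then $\|A^{\boxtimes j}\|_*=\|F\|_*^j$ for all $j$. If $\rho$ is $\eps$-far from separable, then
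\[
\|A^{\boxtimes j}\|_*\ge\frac{\|F\|_*^j}{4\sqrt{\Delta(j,\eps,d)}} .
\]
\end{corollary}
\begin{proof}
Normalize $\|F\|_*=1$ and let $F=T\rho$ be the polar decomposition, with $T$ a partial isometry. Suppose that $\rho=\sum_ap_ax_ax_a^*$ is a convex combination with product vectors $x_a$. Then $F=\sum_ap_a(Tx_a)x_a^*$, so $\|A\|_*\le1$. The first claim follows from \eqref{eq:sandwich}.

For the second claim, \eqref{eq:sandwich} lets us assume that $\Delta\le1/16$. Take $Q$ as in \eqref{eq:Q}, and define a $d$-tensor $B$ by $\flat(B)=T^{\otimes j}Q$. Then
\[
\langle A^{\boxtimes j},B\rangle=\tr(Q\rho^{\boxtimes j})\ge1/2,\qquad\|B\|_\sigma\le\|Q\|_\sigma^{1/2}\le2\sqrt\Delta .
\]
The claim follows by duality.
\end{proof}

\section{Dependence on the base field}\label{sec:base}

We used complex scalars in Lemma~\ref{lem:hessian}. Over $\R$, the second derivative at a maximizer is bounded on one side only. The following example shows that this restriction cannot be avoided. Let
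\[
B=\tfrac12(e_1\otimes e_1\otimes e_2+e_1\otimes e_2\otimes e_1+e_2\otimes e_1\otimes e_1-e_2\otimes e_2\otimes e_2)\in\R^{2\times2\times2}.
\]
By \cite[Lemma~6.1]{FL}, its real norms are $\|B\|_{\sigma,\R}=1/2$ and $\|B\|_{*,\R}=2$, and
\[
B=\frac1{\sqrt2}(u^{\otimes3}+\bar u^{\otimes3}),\qquad u=\frac{ie_1-e_2}{\sqrt2}.
\]
Since $u$ and $\bar u$ are orthonormal, $\|\flat(B)\|_\sigma=1/\sqrt2$ and $\|\flat(B)\|_*=\sqrt2$. So each real norm of $B$ differs from that of its flattening by a factor of $\sqrt2$.

\begin{proposition}
For all $j\ge1$,
\[
\|B^{\boxtimes j}\|_{\sigma,\R}\ge\frac1{\sqrt2}\|\flat(B)\|_\sigma^j,\qquad\|B^{\boxtimes j}\|_{*,\R}\le\sqrt2\,\|\flat(B)\|_*^j .
\]
\end{proposition}
\begin{proof}
We have $B^{\boxtimes j}=2^{-j/2}\sum_ww^{\otimes3}$, where $w$ runs over the $2^j$ orthonormal vectors $w_1\otimes\dots\otimes w_j$ with $w_l\in\{u,\bar u\}$. These form $2^{j-1}$ conjugate pairs, which determine mutually orthogonal real planes. So $B^{\boxtimes j}$ is an orthogonal sum of $2^{j-1}$ real isometric copies of $2^{-(j-1)/2}B$. Restricting to one plane gives $\|B^{\boxtimes j}\|_{\sigma,\R}\ge2^{-(j+1)/2}$. The triangle inequality gives $\|B^{\boxtimes j}\|_{*,\R}\le2^{(j+1)/2}$.
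\end{proof}

\section{Parallel repetition for unentangled proofs}\label{sec:qma}

On a fixed input, a verifier that receives $d$ unentangled quantum proofs is described by a test $M$ on $d$ parties. It has completeness $a$ and soundness $b$ if $\|M\|_\sigma\ge a$ on yes-instances and $\|M\|_\sigma\le b$ on no-instances. In the $j$-fold \emph{parallel repetition}, each prover sends $j$ registers, which that prover may entangle arbitrarily. The original verifier is run once on each of the $j$ copies.

\begin{theorem}\label{thm:qma}
Consider a verifier with $d\ge2$ unentangled proofs of any length, completeness $a$, and soundness $b$. Let $\eps=a-b>0$. Suppose that the $j$-fold parallel repetition accepts when at least $(a+b)j/2$ of the runs accept. Then it has completeness at least $1-e^{-\eps^2j/2}$ and soundness at most $5\Delta(j,\eps,d)$. In particular, $j=O(d^2m^2/\eps^7)$ repetitions make both errors at most $2^{-m}$, for any $m\ge1$.
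\end{theorem}
\begin{proof}
On a yes-instance, each prover sends $j$ copies of an optimal proof. The runs are then independent, and Hoeffding's inequality gives the completeness.

On a no-instance, by convexity we may assume that the proofs form a product vector $x$. The probability that the accepting runs are exactly those in a set $S$ is
\[
x^*\prod_{i\in S}M_i\prod_{i\notin S}(I-M_i)\,x=\E_x\prod_{i\in S}t_i\prod_{i\notin S}(1-t_i).
\]
So the results of the runs may be generated by drawing $t$ and then tossing independent coins with biases $t_1,\dots,t_j$. If the repeated verifier accepts, then either $\bar t\ge b+\eps/4$, or the fraction of accepting runs exceeds $\bar t$ by at least $\eps/4$. By \eqref{eq:quarter} and Hoeffding's inequality, the total probability of these events is at most $4\Delta+e^{-\eps^2j/8}\le5\Delta$.
\end{proof}

If $a=1$, the repeated verifier may instead require all runs to accept. This preserves perfect completeness, and Theorem~\ref{thm:main} gives the same soundness bound. In both cases the number of repetitions is independent of the length of the proofs.

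\end{document}
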